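# Optimal RIPless compressed sensing: the Lasso without extra logarithms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Candès and Plan showed that the Lasso recovers a fixed, nearly $s$-sparse vector in dimension $n$ from $O(\mu s\log n)$ noisy isotropic measurements of coherence $\mu$. Their error bound exceeds the optimal one by a polylogarithmic factor. We remove this factor at the same sample size, where restricted isometry can fail. We also obtain the optimal dependence on the failure probability, and extend the error bounds to every well-conditioned covariance. As a consequence, $O(s\log n)$ random samples suffice for $\ell_\infty/\ell_2$ and $\ell_2/\ell_2$ sparse Fourier recovery on every finite abelian group of order $n$.

## 1. Introduction

### Setting

Let $\mathbb F\in\{\mathbb R,\mathbb C\}$, $n\ge2$ and $1\le s\le n$. Let $a_1,\dots,a_m$ be independent copies of a random row vector $a\in\mathbb C^n$. Assume, for some $\mu,\kappa\ge1$, that
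$$\|a\|_\infty^2\le\mu,\qquad \kappa^{-1}\|u\|_2^2\le \mathbb E|au|^2\le\kappa\|u\|_2^2\quad(u\in\mathbb F^n).$$
The *isotropic* case is $\kappa=1$. Let $A$ have rows $a_i/\sqrt m$. For a fixed $x\in\mathbb F^n$ we observe
$$y=Ax+z,\qquad z=\sigma\zeta/\sqrt m .$$
We use the real inner product $\langle u,v\rangle=\operatorname{Re}\sum_j\bar u_jv_j$. The noise $\zeta$ is independent of $A$ and *sub-Gaussian*, meaning that $\mathbb Ee^{\langle t,\zeta\rangle}\le e^{\|t\|_2^2/2}$ for all $t$.

The Lasso estimate $\hat x$ is any minimizer over $\mathbb F^n$ of
$$\tfrac12\|Au-y\|_2^2+\lambda\|u\|_1 .$$
When $\lambda=\sigma=0$, it means basis pursuit: any minimizer of $\|u\|_1$ subject to $Au=y$. We write $x_s$ for a best $s$-term approximation of $x$.

### Previous results

**At the minimal sample size.** For $\kappa=1$, Candès and Plan [1] take $\lambda=10\sigma\sqrt{\log n/m}$ and $C(1+\beta)\mu s\log n\le m\le n$. They prove that, with probability $1-6/n-6e^{-\beta}$,
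$$\|\hat x-x\|_2\le C(1+\alpha_{\rm CP})\Big[\frac{\|x-x_s\|_1}{\sqrt s}+\sigma\sqrt{\frac{s\log n}m}\Big].\tag{1}$$
The factor $\alpha_{\rm CP}$ can be a power of $\log n$, namely $\log^2n$ in the 2010 version. For exact recovery, the golfing method gives failure probability $\varepsilon$ from $C\mu s[\log(n/\varepsilon)+\log s\log(s/\varepsilon)]$ samples [2].

Candès and Plan ask which covariances can replace the identity. They conjecture that a small constant perturbation is allowed [1, §5 and Appendix B]. Kueng and Gross [3] treat noiseless anisotropic measurements, under a coherence assumption that also involves the inverse covariance.

**With more samples.** The restricted isometry property (RIP) gives (1) without $\alpha_{\rm CP}$. For bounded $\mu$ it holds with $O(s\log^2s\log n)$ samples [4, 5]. Burstein, Iosevich and Krause [6] recently reduced this to $O(s\log(2s)\log(2en/s))$ for flat orthogonal transforms. This order is necessary for Walsh matrices [7], so the RIP of order $s$ cannot give optimal error from $O(s\log n)$ samples.

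**Sparse Fourier transforms.** Indyk and Kapralov [8] obtain $\ell_2/\ell_2$ recovery from $O_d(s\log n)$ samples in fixed dimension $d$. The best bound uniform in the dimension is $O(s\log s\log n)$, due to Nakos, Song and Wang [9] and, with sublinear decoding time, to Cheraghchi and Lyu [10]. The lower bound is $\Omega(s\log(n/s))$ [11]. Removing the factor $\log s$ is listed as open in [10].

### New results

For $0<\varepsilon\le1/2$ put
$$\ell=\log\frac{4mn}{\varepsilon},\qquad \lambda_0=5\sigma\sqrt{\frac{\kappa\log(6n/\varepsilon)}m},\qquad \alpha=\sqrt{\frac{\mu s\log(2n)\log(2m)}m}.$$
If $m\le n$, as in [1], then $\ell\asymp\log(n/\varepsilon)$.

**Theorem 1.** *There are constants $K,C$, depending only on $\kappa$, with the following property. Fix $x$ and $\lambda\ge\lambda_0$. Assume one of:*

- *(I) $\kappa=1$ and $m\ge K\mu s\,\ell$;*
- *(II) $m\ge K\mu s\big(\ell+\sqrt{\log(2/\varepsilon)\log(2n)\log(2m)}\big)$.*

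*(a) If $\lambda\ge\|x-x_s\|_1/s$, then with probability at least $1-\varepsilon$ every minimizer satisfies*
$$\|\hat x-x\|_2+s^{-1/2}\|\hat x-x\|_1\le C\lambda\sqrt s .$$

*(b) Without that restriction on $\lambda$, with probability at least $1-\varepsilon$ every minimizer satisfies*
$$\|\hat x-x\|_2+s^{-1/2}\|\hat x-x\|_1\le C\Big[\lambda\sqrt s+(1+\alpha)\frac{\|x-x_s\|_1}{\sqrt s}\Big].$$

*(c) Under (I), if $\lambda\ge\|x-x_s\|_2/\sqrt s$, then with probability at least $0.99-\varepsilon$ every minimizer satisfies $\|\hat x-x\|_2\le C\lambda\sqrt s$.*

The choice $\lambda=\lambda_0+\|x-x_s\|_1/s$ in (a) gives (1) with no factor $\alpha_{\rm CP}$.

Part (b) covers the exact tuning of [1] when $\kappa=1$, $\varepsilon=1/n$ and $n\ge3$. The extra factor disappears from the noise term, and on the approximation term it drops to $\alpha\le\sqrt{\log 2m}$. Failure probability $1/n$ now costs $O(\mu s\log n)$ samples, compared with $O(\mu s\log^2n)$ in [1].

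For $m\le n$ and $\varepsilon=e^{-\beta}$, condition (II) follows from $m\ge C_\kappa(1+\beta)\mu s\log n$. This answers the covariance question of [1] for the Lasso and basis pursuit. It also covers stochastic incoherence, which [1, Appendix B] reduces by conditioning to bounded rows with nearly isotropic covariance.

The penalty in (a) and (c) depends on the size of the tail of $x$. The next theorem needs no such knowledge.

**Theorem 2.** *Assume (I) and $\varepsilon\le0.01$. There is an estimator that uses $5m$ measurements, is given only $s,\sigma,\varepsilon$, solves $O(\log mn)$ Lasso problems, and returns a $2s$-sparse vector $\tilde x$ satisfying*
$$\|\tilde x-x\|_\infty\le C\tau,\qquad\|\tilde x-x\|_2\le C\tau\sqrt s .$$
*This holds with probability at least $1-\varepsilon$ for $\tau=\lambda_0+\|x-x_s\|_1/s$. It holds with probability at least $0.9$ for $\tau=\lambda_0+\|x-x_s\|_2/\sqrt s$.*

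Evaluating a function at a uniformly random point of a finite abelian group is an isotropic measurement of its Fourier coefficients, with $\mu=1$. Theorem 2 with $\sigma=0$ therefore gives $\ell_\infty/\ell_2$ and $\ell_2/\ell_2$ recovery from **$O(s\log n)$ nonadaptive samples on every finite abelian group**. No tail estimate or dynamic-range bound is required. This matches the lower bound [11] for $s\le n^{1-c}$. The improvement is in sample complexity; we do not claim the running times of [8–10].

The factor $\alpha$ in Theorem 1(b) cannot be reduced in a statement about all minimizers.

**Proposition 3.** *Let $k\ge3$, $n=2^{4k}$ and $m=k^22^k/8$. There are an isotropic ensemble with $\mu=2$ and a vector $x$ such that, with probability at least $1-2^{2-k}$, some basis pursuit minimizer satisfies*
$$\|\hat x-x\|_2\ge c\,\alpha\,\|x-x_s\|_1/\sqrt s\qquad\text{for every }s.$$

The sample size in (I) is also optimal when $m\le n$ and $\varepsilon\le1/n$, by the following version of an example in [1]. Sample rows of a suitably scaled block-diagonal matrix with $\mu$ Walsh blocks. Let $x$ be a multiple of the indicator of an $s$-element subspace in one block, with $\mu s\ge2$. Then $Ax=0$ with probability $(1-1/(\mu s))^m$, so every method needs $m\gtrsim\mu s\log(1/\varepsilon)$.

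### Method

We compare $\hat x$ with a noiseless Lasso solution, as van de Geer [12] does for Gaussian designs. The comparison point violates the optimality conditions by about $\lambda\sqrt{s/\log n}$ in $\ell_2$. It therefore suffices to control $A$ on a fixed set of $O(s)$ coordinates together with about $s/\log n$ arbitrary ones.

Section 3 proves such a "weak RIP", adding a vector-valued estimate to the entropic encoding of [6]. Section 4 constructs the comparison point. The optimal failure probability comes from an energy-increment argument, Lemma 8.

## 2. Preliminaries

Adjoints and operator norms refer to the real inner product. Put $G=A^*A$ and $\Gamma=\mathbb EG$. Let $\mathbb F^S$ be the space of vectors supported on $S$, let $u_S$ be the projection of $u$ onto it, and let $M_{SS}$ be the compression of an operator $M$ to it. Note that $|au|\le\sqrt\mu\|u\|_1$ and $\|a^*w\|_\infty\le\sqrt\mu|w|$. Set
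$$L=\frac m{\mu s}\ge K\ell,\qquad \Lambda=\log(2n)\log(2m)+\log(1/\varepsilon)\le\ell\log(2n)\le\ell^2 .$$

Constants $C$ depend only on $\kappa$, and never on $K$, which is chosen last. It suffices to prove intermediate statements with failure probability $O(\varepsilon)$ for $\varepsilon\le0.01$, because dividing $\varepsilon$ by a constant only changes constants. The numerical value in $\lambda_0$ matters only once, in Section 5.

We use three standard estimates. In each, $S$ and $d$ are deterministic.

**(F1)** If $|S|\le Cs$ and $1\le t\le L$, then with probability at least $1-4|S|e^{-t}$,
$$\|(G-\Gamma)_{SS}\|\le C\sqrt{t/L}.$$

This is the matrix Bernstein inequality [13]. Indeed, $\|(a^*a)_{SS}\|\le\mu|S|$ and $\|\mathbb E[(a^*a)_{SS}]^2\|\le\kappa\mu|S|$.

**(F2)** If $\|d\|_1\le Cs\tau$, $\|d\|_2\le C\sqrt s\,\tau$ and $1\le t\le L$, then with probability at least $1-2e^{-t}$,
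$$\|((G-\Gamma)d)_S\|_2\le C\tau\sqrt{|S|t/L}.$$

This is Bernstein's inequality in Hilbert space [14]. The vector $(a^*ad)_S$ has norm at most $C\mu s\tau\sqrt{|S|}$ and second moment at most $C\mu s\tau^2|S|$. Taking singletons for $S$ gives $\ell_\infty$ bounds.

**(F3)** For every $d$,
$$\mathbb E\|((G-\Gamma)d)_S\|_2^2\le\frac{\kappa\mu|S|}m\|d\|_2^2,\qquad \mathbb E\|(G-\Gamma)d\|_\infty\le C\sqrt{\frac{\mu\log 2n}m}\,\|d\|_2 .$$

The first inequality is a variance computation. For the second, symmetrization and the maximal inequality for Rademacher sums give the bound $Cm^{-1}\sqrt{\mu\log 2n}\;\mathbb E(\sum_i|a_id|^2)^{1/2}$. Now apply Jensen's inequality.

We also need a simple form of the inequality in [15].

**Lemma 4.** *If $\zeta$ is sub-Gaussian and $V$ is linear, then*
$$\mathbb P\big(\|V\zeta\|^2>2\|V\|_{\rm HS}^2+4t\|V\|^2\big)\le e^{-t}.$$

*Proof.* We may assume $V\ne0$. Let $\theta=1/(4\|V\|^2)$, let $\varsigma_j$ be the singular values of $V$, and let $g$ be an independent standard Gaussian vector. Then
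$$\mathbb Ee^{\theta\|V\zeta\|^2}=\mathbb Ee^{\sqrt{2\theta}\langle V^*g,\zeta\rangle}\le\mathbb Ee^{\theta\|V^*g\|^2}=\prod_j(1-2\theta\varsigma_j^2)^{-1/2}\le e^{2\theta\|V\|_{\rm HS}^2}.$$
Apply Markov's inequality. ∎

**Swapping.** Let $A'$ be an independent copy of $A$, with Gram operator $G'$. Define
$$N(u)=(\|Au\|_2^2+\|A'u\|_2^2)^{1/2},\qquad\Delta=G-G',$$
$$\Delta_w=\frac1m\sum_iw_i\big(a_i^*a_i-(a_i')^*a_i'\big)\qquad(w\in\mathbb R^m).$$
Let $\xi\in\{\pm1\}^m$ be uniform and independent of $A,A'$. Exchanging $a_i$ and $a_i'$ whenever $\xi_i=-1$ preserves both the law of $(A,A')$ and the seminorm $N$. Hence
$$(N,\Delta)\ \text{ has the same law as }\ (N,\Delta_\xi).\tag{2}$$

## 3. A weak RIP with two logarithms

**Theorem 5.** *Let $S$ be fixed with $|S|\le s$, let $0<\delta<1$, and let $m\ge C_{\delta,\kappa}\,\mu s\ell$. With probability at least $1-6\varepsilon$, every $u\in\mathbb F^n$ satisfies*
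$$|\langle(G-\Gamma)u,u\rangle|\le\delta\|u\|_2^2+C_{\delta,\kappa}\frac{\mu\Lambda}m\|u_{S^c}\|_1^2 .$$

Thus each arbitrary extra coordinate costs $O(\mu\Lambda)$ samples. The corresponding cost in the 2010 version of [1] is $O(\beta\mu\log^5n)$.

**Lemma 6.** *Fix rows with $\|a_i\|_\infty^2\le\mu$ and a set $S$ with $|S|\le s$. Let $0<\eta\le1/2$ and $J=\lceil\log_4m\rceil$, and assume $\mu s(J+1)\le\eta^2m$. With probability at least $1-\varepsilon$ over $\xi$, all $p\in\mathbb F^S$ and $v\in\mathbb F^n$ satisfy*
$$\frac1m\Big|\sum_i\xi_i\big(|a_i(p+v)|^2-|a_ip|^2\big)\Big|\le C\eta\big(\|Ap\|_2^2+\|p\|_2^2+\|Av\|_2^2\big)+\frac{C\mu\Lambda}{\eta^3m}\|v\|_1^2 .$$

*Proof.* By homogeneity assume $\sqrt\mu\|v\|_1=1$. Write $b_i=a_iv$ and $c_i=a_ip$.

*Step 1: encoding $v$.* This step follows the entropic descent of [6]. Let $\Omega$ consist of the at most $4n$ vectors $\sqrt{2/\mu}\,\omega e_j$, where $\omega\in\{\pm1,\pm\mathrm i\}\cap\mathbb F$. Then $v$ is the mean of a probability distribution $Q$ on $\Omega$. Call the $4m$ functionals $\pm\operatorname{Re}(a_i\,\cdot)/\sqrt2$ and $\pm\operatorname{Im}(a_i\,\cdot)/\sqrt2$ *tests*. They are bounded by $1$ on $\Omega$.

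Start with the uniform distribution $P$ on $\Omega$, and run stages $k=0,\dots,J$ with $\theta_k=\eta2^{-k-1}$. During stage $k$, as long as some test $g$ has $g(v)-\mathbb E_Pg>\theta_k$, replace $P$ by the distribution proportional to $Pe^{\theta_kg}$. By Hoeffding's lemma, this decreases $\mathrm{KL}(Q\|P)$ by
$$\theta_kg(v)-\log\mathbb E_Pe^{\theta_kg}\ge\theta_k^2/2 .$$
Initially $\mathrm{KL}(Q\|P)\le\log4n$. So if stage $k$ makes $n_k$ updates, then $\sum_k4^{-k}n_k\le8\eta^{-2}\log 4n$. The mean $v^k$ of $P$ at the end of stage $k$ satisfies
$$\max_i|a_i(v-v^k)|\le\eta2^{-k}.$$

Let $w_k$ be the word listing the tests used in stages $0,\dots,k$, with a marker after each stage. The alphabet has $4m+1$ letters. Since $|w_k|=\sum_{j\le k}(n_j+1)$,
$$\sum_k4^{-k}|w_k|\le C\eta^{-2}\log 2n.\tag{3}$$

Define disjoint sets and vectors by
$$I_k=\{i\notin I_0\cup\dots\cup I_{k-1}:|a_iv^k|>2^{-k}\},\qquad f^k=(a_iv^k\,\mathbf 1_{i\in I_k})_i,\qquad f=\sum_kf^k.$$
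The word $w_k$ determines $I_k$ and $f^k$. Comparison with stage $k-1$, or with $|b_i|\le1$ when $k=0$, gives $\|f^k\|_\infty\le4\cdot2^{-k}$.

On $\bigcup_kI_k$ we have $|b_i-f_i|\le\eta|f_i|$. Elsewhere $|b_i|\le2/\sqrt m$. Thus $\|b-f\|_2\le\eta\|f\|_2+2$, which yields
$$\|f\|_2\le2\|b\|_2+4,\qquad\|b-f\|_2\le2\eta\|b\|_2+4.\tag{4}$$

*Step 2: a union bound over words.* For each word $w$ that can occur as some $w_k$, let $I_w$ and $f^w$ be the set and vector it determines. Put
$$t_w=|w|\log(8m+2)+\log(3/\varepsilon),\qquad\|p\|_w^2=\sum_{i\in I_w}|a_ip|^2+\frac m{J+1}\|p\|_2^2 .$$
Consider the linear map sending $\xi\in\mathbb R^m$ to the functional $p\mapsto\sum_i\xi_i\langle f_i^w,a_ip\rangle$ on the Euclidean space $(\mathbb F^S,\|\cdot\|_w)$. By Cauchy–Schwarz, its operator norm is at most $\|f^w\|_\infty$. Its squared Hilbert–Schmidt norm is at most
$$\|f^w\|_2^2\,\mu s(J+1)/m\le\eta^2\|f^w\|_2^2.$$

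By Lemma 4 and Hoeffding's inequality, with probability at least $1-3e^{-t_w}$ we have both
$$\Big|\sum_i\xi_i\langle f_i^w,a_ip\rangle\Big|\le\|p\|_w\big(2\eta^2\|f^w\|_2^2+4t_w\|f^w\|_\infty^2\big)^{1/2}\quad\text{for all }p\in\mathbb F^S,$$
$$\Big|\sum_i\xi_i|f_i^w|^2\Big|\le\sqrt{2t_w}\,\|f^w\|_\infty\|f^w\|_2 .$$
Since $\sum_w3e^{-t_w}\le\varepsilon$, we may assume that these hold for all words.

*Step 3: summation.* By (3),
$$B:=\sum_kt_{w_k}\|f^k\|_\infty^2\le C\eta^{-2}\Lambda.$$
Disjointness of the $I_k$ gives $\sum_k\|p\|_{w_k}^2\le\|c\|_2^2+m\|p\|_2^2$. Summing the bounds of Step 2 with Cauchy–Schwarz,
$$\begin{aligned}\Big|\sum_i\xi_i\big(|f_i|^2+2\langle f_i,c_i\rangle\big)\Big|&\le\sqrt{2B}\,\|f\|_2+2\big(\|c\|_2^2+m\|p\|_2^2\big)^{1/2}\big(2\eta^2\|f\|_2^2+4B\big)^{1/2}\\&\le C\eta\big(\|f\|_2^2+\|c\|_2^2+m\|p\|_2^2\big)+CB/\eta .\end{aligned}$$
By (4), replacing $f$ by $b$ on the left changes it by at most
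$$\|b-f\|_2(\|b\|_2+\|f\|_2+2\|c\|_2)\le C\eta(\|b\|_2^2+\|c\|_2^2)+C/\eta.$$
Bound $\|f\|_2$ by (4) and divide by $m$. ∎

*Proof of Theorem 5.* Let $\eta$ be small, and put $R(u)=\mu\Lambda\|u_{S^c}\|_1^2/m$. Apply Lemma 6 to both $A$ and $A'$ and use (2). With probability at least $1-2\varepsilon$, all $u$ satisfy
$$|\langle\Delta u,u\rangle-\langle\Delta u_S,u_S\rangle|\le C\eta\big(N(u_S)^2+\|u_S\|_2^2+N(u_{S^c})^2\big)+C\eta^{-3}R(u).$$

By (F1), outside a further event of probability $2\varepsilon$, we have $\|\Delta_{SS}\|\le\eta$ and $N(u_S)\le C\|u\|_2$ for all $u$. Also
$$N(u_{S^c})\le N(u)+N(u_S),\qquad N(u)^2\le2\|A'u\|_2^2+|\langle\Delta u,u\rangle|.$$
For small $\eta$ the last term can be absorbed. So with probability at least $1-4\varepsilon$,
$$|\langle\Delta u,u\rangle|\le C\eta(\|A'u\|_2^2+\|u\|_2^2)+C\eta^{-3}R(u)\quad\text{for all }u.\tag{5}$$

For a fixed $u$, the variance of $\|A'u\|_2^2$ is at most $\kappa\mu\|u\|_1^2\|u\|_2^2/m$. Moreover $\|u\|_1\le\sqrt s\|u\|_2+\|u_{S^c}\|_1$. By Chebyshev's inequality, with probability at least $3/4$,
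$$|\langle(G'-\Gamma)u,u\rangle|\le C\eta\|u\|_2^2+C\eta^{-1}R(u).\tag{6}$$

Together, (5) and (6) imply
$$|\langle(G-\Gamma)u,u\rangle|\le C\eta\|u\|_2^2+C\eta^{-3}R(u).$$
If $A$ violates this for some $u$, then (5) fails with conditional probability at least $3/4$ over $A'$. Such matrices $A$ therefore have probability at most $16\varepsilon/3$. Take $\eta=\delta/C$. ∎

We record the form used below. Put
$$r=\max\{m/(\mu\Lambda),\ \sqrt{L/\ell}\}.$$
For a fixed $S$ with $|S|\le Cs$, the following event $\mathcal W$ has probability at least $1-7\varepsilon$. First, $\|(G-\Gamma)_{S'S'}\|\le1/4$ for every set $S'=S\cup\{j,k\}$. Second, for all $u$,
$$\|u\|_2\le C_1\big(\|Au\|_2+r^{-1/2}\|u_{S^c}\|_1\big),\qquad\|Au\|_2\le C_1\big(\|u\|_2+r^{-1/2}\|u_{S^c}\|_1\big).\tag{7}$$

Indeed, (F1) and a union bound show that all these compressions have norm at most $C\sqrt{\ell/L}$. Expanding $u_{S^c}$ in coordinates then gives
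$$|\langle(G-\Gamma)u,u\rangle|\le C\sqrt{\ell/L}\,(\|u_S\|_2+\|u_{S^c}\|_1)^2.$$
This proves (7) when $r=\sqrt{L/\ell}$. Theorem 5, with $\delta=1/(2\kappa)$ and $Cs$ in place of $s$, proves it when $r=m/(\mu\Lambda)$.

The bounds on $L$ and $\Lambda$ give
$$r\ge K^2s/L,\qquad r\ge Ks/\log(2n),\qquad r\ge\sqrt K,\qquad\sqrt{s/r}\le1+\alpha.\tag{8}$$

## 4. The comparison point

Call $\gamma\ge0$ *admissible* if $\gamma\le C\sqrt s$ and $\gamma\le\sqrt r/(16C_1)$.

Let $\tau>0$, and let $S$ be a deterministic set with $|S|\le Cs$. A *certificate at level $\tau$* consists of $x^\circ\in\mathbb F^S$, a subgradient $v\in\partial\|x^\circ\|_1$ and a vector $e$ such that, for some admissible $\gamma$,
$$G(x-x^\circ)=\tau(v+e),\qquad\|x-x^\circ\|_2+\|A(x-x^\circ)\|_2\le C\tau\sqrt s,\tag{9}$$
$$\|v_{S^c}\|_\infty\le\tfrac18,\qquad|\langle e,h\rangle|\le\tfrac18\|h_{S^c}\|_1+\gamma\|h\|_2\quad\text{for all }h.\tag{10}$$

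**Proposition 7.**

*(i) Under (I) or (II), suppose $\tau\ge\|x-x_s\|_1/s$. For a suitable $S$ with $\|x_{S^c}\|_1\le2s\tau$, a certificate exists with probability $1-O(\varepsilon)$.*

*(ii) Under (I), suppose $\tau\ge\|x-x_s\|_2/\sqrt s$. For a suitable $S$, a certificate exists with probability $0.99-O(\varepsilon)$.*

By scaling we take $\tau=1$ in the proof.

### 4.1. Proof under (II)

Here $\sum_j\min(|x_j|,1)\le2s$. So $S_0=\{j:|x_j|>1\}$ satisfies $|S_0|\le2s$ and $\|x_{S_0^c}\|_2^2\le\|x_{S_0^c}\|_1\le2s$.

Let $x^\circ$ minimize $\frac12\langle\Gamma(x-u),x-u\rangle+\|u\|_1$, and put $d=x-x^\circ$. Then $v:=\Gamma d$ lies in $\partial\|x^\circ\|_1$. Comparison with $u=x_{S_0}$ gives
$$\|d\|_2^2/(2\kappa)\le\kappa s+\sqrt{2s}\,\|d\|_2,$$
so $\|d\|_2\le C\sqrt s$. The deterministic set $S=S_0\cup\{j:|v_j|>1/8\}$ therefore has size at most $Cs$. It contains the support of $x^\circ$, so $\|d\|_1\le Cs$.

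Put $e=(G-\Gamma)d$. By (F2), with probability $1-O(\varepsilon)$,
$$\|e\|_\infty\le\tfrac18,\qquad\|e_S\|_2\le\gamma:=C\sqrt{s\log(2/\varepsilon)/L}.$$
Condition (II) gives $\gamma^2/r\le C\Lambda\log(2/\varepsilon)/L^2\le C/K^2$, so $\gamma$ is admissible. Finally, $\|Ad\|_2^2=\langle v+e,d\rangle\le Cs$. ∎

### 4.2. A self-consistent shift

Under (I), the factor $\log(2/\varepsilon)$ in $\gamma^2$ is too expensive. The next lemma shows that a large deviation of random signs can be absorbed into a short shift chosen from a small set. The map that measures the deviation may depend on the shift in any way.

**Lemma 8.** *Let $k\ge1$ be an integer. To each $w\in\mathbb R^m$ with $\|w\|_2\le6\sqrt k$, assign a linear map $V_w$ from $\mathbb R^m$ into a Euclidean space. There is a deterministic set $\mathcal N$ of at most $10^k$ such vectors with the following property. With probability at least $1-2e^{-2k}$, some $w\in\mathcal N$ satisfies*
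$$\|V_w(\xi-w)\|\le6\|V_w\|_{\rm HS}.\tag{11}$$

*Proof.* Set $V_w=0$ for all other $w$. Put $\Psi(w)=\langle w,\xi\rangle-\|w\|_2^2/2$. For fixed $w$ we have $\mathbb Ee^{\Psi(w)}\le1$.

Build a deterministic tree whose nodes carry a vector and a weight. The root has vector $0$ and weight $0$. At a node $w$, for each $1\le j\le m$, let $E_j$ be the span of the first $j$ right singular vectors of $V_w$. Choose a $\frac12$-net of the unit sphere of $E_j$ with at most $5^j$ points. Each net point $\theta$ gives a child $w+3\sqrt j\,\theta$, whose weight exceeds that of $w$ by $j$.

There are at most $2^{q-1}5^q$ nodes of weight $q\ge1$. Hence at most $10^k$ nodes have weight at most $k$.

Suppose that (11) fails at a node $w$. Summation by parts over the decreasing singular values gives a $j$ for which the projection of $\xi-w$ onto $E_j$ has norm greater than $6\sqrt j$. Some net point then has $\langle\theta,\xi-w\rangle\ge3\sqrt j$, and
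$$\Psi(w+3\sqrt j\,\theta)-\Psi(w)=3\sqrt j\,\langle\theta,\xi-w\rangle-9j/2\ge9j/2 .$$
Starting at the root, move to such a child as long as (11) fails. Every visited node of weight $q$ has $\Psi\ge9q/2$.

The probability that some node of weight $q>k$ has $\Psi\ge9q/2$ is at most
$$\sum_{q>k}10^qe^{-9q/2}\le e^{-2k}.$$
Outside this event, the walk stops at a node of weight at most $k$, where (11) holds and $\Psi\ge0$.

By Hoeffding's inequality, $\mathbb P(\Psi(w)\ge0)\le e^{-\|w\|_2^2/8}$. So the walk stops at such a node with $\|w\|_2>6\sqrt k$ with probability at most $10^ke^{-9k/2}\le e^{-2k}$. Let $\mathcal N$ consist of the vectors of norm at most $6\sqrt k$ at nodes of weight at most $k$. ∎

### 4.3. Proof under (I)

In both parts of Proposition 7 we have $\sum_j\min(|x_j|^2,1)\le2s$. Put $S=\{j:|x_j|>1/8\}$. Then $|S|\le128s$ and $\|x_{S^c}\|_2^2\le2s$. Let
$$\mathcal T=\{\|Ax_{S^c}\|_2^2\le200s\}.$$
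Markov's inequality gives $\mathbb P(\mathcal T)\ge0.99$. In part (i) we also have $\|x_{S^c}\|_1\le2s$, so $|ax_{S^c}|^2\le4\mu s^2$. Bernstein's inequality then gives $\mathbb P(\mathcal T)\ge1-e^{-cL}\ge1-\varepsilon$.

Call $A$ *regular* if $\mathcal W$ and $\mathcal T$ hold. It suffices to prove
$$\mathbb P(A\text{ is regular and has no certificate})\le6\varepsilon.\tag{12}$$

**Step 1: fixed points.** Let $\Phi(g)\in\mathbb F^S$ be the soft thresholding of $x_S+g_S$ at level $1$. It is a $1$-Lipschitz function of $g_S$. The equation $u=\Phi(g)$ says that $(x+g-u)_S$ is a subgradient at $u$ of the $\ell_1$ norm on $\mathbb F^S$.

If $\|M_{SS}\|\le1/2$, then $u\mapsto\Phi(M(x-u))$ is a $\frac12$-contraction of $\mathbb F^S$. Denote its fixed point by $x[M]$. Since $\|x_S-\Phi(g)\|_2\le\sqrt{|S|}+\|g_S\|_2$,
$$\|x_S-x[M]\|_2\le2\sqrt{|S|}+2\|(Mx_{S^c})_S\|_2.\tag{13}$$

**Step 2: the symmetrized problem.** Let $\mathcal G$ be the event that $N(x_{S^c})\le20\sqrt s$ and $N(p)\le2\|p\|_2$ for all $p\in\mathbb F^S$. Let $\mathcal E$ be the event that some $x^\sharp\in\mathbb F^S$ satisfies
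$$\|x^\sharp-\Phi(\Delta(x-x^\sharp))\|_2\le C\sqrt{s/L},\qquad\|\Delta(x-x^\sharp)\|_\infty\le C\sqrt{\ell/L}.\tag{14}$$
We claim that
$$\mathbb P(\mathcal G\setminus\mathcal E)\le3\varepsilon.\tag{15}$$
The event $\mathcal G$ depends only on $N$, and $\mathcal E$ only on $\Delta$. By (2), we may fix $(A,A')\in\mathcal G$ and prove (14) for $\Delta_\xi$, with probability at least $1-3\varepsilon$ over $\xi$.

For any $u$ and $j$, the map $w\mapsto(\Delta_wu)_j$ has Hilbert–Schmidt norm at most $\sqrt{2\mu/m}\,N(u)$. Hence
$$\big\|w\mapsto(\Delta_wu)_S\big\|_{\rm HS}\le16\,N(u)/\sqrt L.\tag{16}$$
Let $k=\lceil\ell\rceil$ and $\|w\|_2\le6\sqrt k$. For large $K$, (16) gives $\|(\Delta_w)_{SS}\|\le1/2$ and $\|(\Delta_wx_{S^c})_S\|_2\le\sqrt s$. Thus $x^w=x[\Delta_w]$ is defined, and (13) gives $N(x-x^w)\le C\sqrt s$.

Apply Lemma 8 to the maps $V_w\,\omega=(\Delta_\omega(x-x^w))_S$. By (16), $\|V_w\|_{\rm HS}\le C\sqrt{s/L}$. With probability at least $1-2\varepsilon$, some $w\in\mathcal N$ therefore satisfies
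$$\|x^w-\Phi(\Delta_\xi(x-x^w))\|_2\le\|V_w(\xi-w)\|_2\le C\sqrt{s/L}.$$

Next apply Lemma 4 to each coordinate of $\Delta_\xi(x-x^w)$, with $t=\log(10^kn/\varepsilon)\le C\ell$. With probability at least $1-\varepsilon$, all $w\in\mathcal N$ satisfy $\|\Delta_\xi(x-x^w)\|_\infty\le C\sqrt{\ell/L}$. This proves (15).

**Step 3: the original problem.** Fix a regular $A$, and define
$$x^\circ=x[G-I],\qquad d=x-x^\circ,\qquad v=(Gd)_S+x_{S^c},\qquad e=((G-I)d)_{S^c}.$$
Thus $x^\circ$ is the noiseless Lasso solution restricted to $S$. Since $d_{S^c}=x_{S^c}$, we have $Gd=v+e$ and $\|v_{S^c}\|_\infty\le1/8$. The fixed-point equation gives $v\in\partial\|x^\circ\|_1$. Regularity gives $\|(Gx_{S^c})_S\|_2\le C\sqrt s$, so (13) yields (9). Only the bound on $e$ remains.

Draw $A'$ and put $g=(G'-I)d$. The vector $d$ does not depend on $A'$. By (F3) and Markov's inequality, with probability at least $1/2$ the matrix $A'$ is regular and
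$$\|g_S\|_2\le C\sqrt{s/L},\qquad\|g\|_\infty\le C\sqrt{\ell/L}.\tag{17}$$
In that case $\mathcal G$ holds and $\|\Delta_{SS}\|\le1/2$.

Suppose that $\mathcal E$ also holds. Since $x^\circ=\Phi(\Delta d+g)$, the $\frac12$-contraction $u\mapsto\Phi(\Delta(x-u))$ moves each of $x^\circ$ and $x^\sharp$ by at most $C\sqrt{s/L}$. Hence $p=x^\sharp-x^\circ$ satisfies $\|p\|_2\le C\sqrt{s/L}$.

Now write
$$(G-I)d=\Delta(x-x^\sharp)+g+\Delta p .$$
By Cauchy–Schwarz, $|\langle\Delta p,h_{S^c}\rangle|\le N(p)N(h_{S^c})$. Using (14), (17), and (7) for both samples, we obtain
$$|\langle e,h\rangle|\le C\sqrt{\ell/L}\,\|h_{S^c}\|_1+C\sqrt{s/L}\,\big(\|h\|_2+r^{-1/2}\|h_{S^c}\|_1\big).$$
By (8), for large $K$ this is (10) with the admissible value $\gamma=C\sqrt{s/L}$.

Consequently, if a regular $A$ has no certificate, then $\mathcal G\setminus\mathcal E$ has conditional probability at least $1/2$ over $A'$. So (15) implies (12). ∎

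## 5. Proof of Theorem 1

We work on $\mathcal W$, with the set $S$ and the certificate of Proposition 7. The level $\tau$ is specified in each part below.

**The noise.** Condition on $A$. The map $\zeta\mapsto(A^*z)_j$ has real rank at most $2$ and squared norm at most $5\kappa\sigma^2/(4m)$. Apply Lemma 4 with $t=\log(2n/\varepsilon)$, using the original value of $\varepsilon$. With probability at least $1-\varepsilon/2$,
$$\|A^*z\|_\infty^2\le5\kappa\sigma^2\log(6n/\varepsilon)/m\le\lambda_0^2/4.\tag{18}$$
The remaining $\varepsilon/2$ covers all the $O(\varepsilon)$ terms, after the rescaling described in Section 2.

Lemma 4 also gives, with failure probability $O(\varepsilon)$,
$$\|(A^*z)_S\|_2\le C\sigma\sqrt{\frac{s+\log(1/\varepsilon)}m}\le C\lambda_0\sqrt{1+\frac s{\log2n}} .$$
By (8), the number $C\sqrt{1+s/\log 2n}$ is admissible. Enlarging $\gamma$ if necessary,
$$|\langle A^*z,h\rangle|\le\lambda\big(\tfrac12\|h_{S^c}\|_1+\gamma\|h\|_2\big)\quad\text{for all }h.\tag{19}$$

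For $\lambda>0$, every minimizer satisfies $A^*(y-A\hat x)=\lambda\hat v$ for some $\hat v\in\partial\|\hat x\|_1$.

**Parts (a) and (c), for $\lambda>0$.** Take $\tau=\lambda$ and $u=\hat x-x^\circ$. By (9),
$$\|Au\|_2^2+\lambda\langle\hat v-v,u\rangle=\lambda\langle e,u\rangle+\langle A^*z,u\rangle .$$
The coordinates in $S$ contribute nonnegatively to $\langle\hat v-v,u\rangle$, by monotonicity of subgradients. The other coordinates contribute at least $\frac78\|u_{S^c}\|_1$. So (10) and (19) give
$$\|Au\|_2^2+\tfrac\lambda4\|u_{S^c}\|_1\le2\gamma\lambda\|u\|_2.\tag{20}$$

By (7) and admissibility,
$$\|u\|_2\le C_1\|Au\|_2+8C_1\gamma r^{-1/2}\|u\|_2\le C_1\|Au\|_2+\tfrac12\|u\|_2 .$$
Substituting this in (20) gives
$$\|u\|_2\le8C_1^2\gamma\lambda\le C\lambda\sqrt s,\qquad \|u_{S^c}\|_1\le8\gamma\|u\|_2\le C\lambda s.$$
Together with (9), this proves both $\ell_2$ bounds. In (a) we also have
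$$\|\hat x-x\|_1\le\sqrt{|S|}\,\|\hat x-x\|_2+\|u_{S^c}\|_1+\|x_{S^c}\|_1\le C\lambda s .$$

**Part (b).** Fix $\tau>0$ with $\tau\ge\max(\lambda,\|x-x_s\|_1/s)$, and put $h=\hat x-x$. Pairing the optimality condition with $h$ and using (19) gives
$$\lambda^{-1}\|Ah\|_2^2+\|\hat x\|_1-\|x\|_1\le\tfrac12\|h_{S^c}\|_1+\gamma\|h\|_2.\tag{21}$$
For basis pursuit, $Ah=0$ and (21) holds with the first term omitted.

We have
$$\|\hat x\|_1\ge\langle v,\hat x\rangle+\tfrac78\|\hat x_{S^c}\|_1,\qquad\|x\|_1\le\langle v,x\rangle+2\|x-x^\circ\|_1.$$
Also $\|x_{S^c}\|_1\le\|x-x^\circ\|_1\le Cs\tau$. Therefore
$$\|\hat x\|_1-\|x\|_1\ge\langle v,h\rangle+\tfrac78\|h_{S^c}\|_1-Cs\tau .$$
By (9) and (10),
$$\langle v,h\rangle\ge-C\sqrt s\|Ah\|_2-\tfrac18\|h_{S^c}\|_1-\gamma\|h\|_2.$$

Insert these bounds in (21). For $\lambda>0$, also use $C\sqrt s\|Ah\|_2\le\|Ah\|_2^2/(2\lambda)+C^2s\lambda/2$. Writing $Z=Cs\tau+2\gamma\|h\|_2$, we get
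$$\|h_{S^c}\|_1\le4Z,\qquad\|Ah\|_2^2\le2\tau Z .$$
Now (7) and admissibility give
$$\|h\|_2\le C\tau\sqrt s+C\big(\tau\sqrt s\,\|h\|_2\big)^{1/2}+Cs\tau/\sqrt r+\tfrac12\|h\|_2 .$$
Hence $\|h\|_2\le C(1+\alpha)\tau\sqrt s$, by (8). It follows that
$$\|h\|_1\le\sqrt{|S|}\|h\|_2+4Z\le C(1+\alpha)s\tau.$$

Take $\tau=\max(\lambda,\|x-x_s\|_1/s)$ if this is positive. Otherwise let $\tau\downarrow0$. Continuity of probability then gives exact recovery with probability at least $1-\varepsilon$. This also proves (a) and (c) for $\lambda=0$. ∎

## 6. Proof of Theorem 2

We use five independent batches of $m$ measurements. As before, we divide $\varepsilon$ by a constant, here also in $\lambda_0$.

Let $H$ keep the $2s$ largest entries of a vector. Put $\bar x=H(x)$ and $t=x-\bar x$. For either choice of $\tau$, we have $\|t\|_\infty\le\tau$ and $\|t\|_2\le\tau\sqrt s$. For the first choice we also have $\|t\|_1\le s\tau$. Since $H(w)$ is a best $2s$-term approximation of $w$,
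$$\|H(w)-\bar x\|_p\le2\|w-\bar x\|_p\qquad(p=2,\infty).\tag{22}$$

For a batch $(A,y)$, define $D(u)=A^*(y-Au)$. Then
$$D(u)-(\bar x-u)=(G-I)(\bar x-u)+t+(G-I)t+A^*z .$$
Consider a list of $O(\log mn)$ vectors $u$, each $2s$-sparse, chosen independently of the batch. Apply (F2) to the first term and (18) to the last. For $(G-I)t$, use (F2) for the first choice of $\tau$, and (F3) with Markov's inequality for the second. For all $u$ in the list, we obtain
$$\|D(u)-(\bar x-u)\|_\infty\le\frac{\|\bar x-u\|_2}{4\sqrt s}+3\tau\le\tfrac12\|\bar x-u\|_\infty+3\tau.\tag{23}$$
The failure probability is $O(\varepsilon)$ for the first choice of $\tau$, and $0.01+O(\varepsilon)$ for the second.

The estimator has five steps, and step $j$ uses only batch $j$. Let $C_2$ be a large absolute constant.

1. Solve the Lasso with penalty $\lambda_0$, and apply $H$ to get $u_*$.
2. Compute $\rho=\|D(u_*)\|_\infty$.
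3. For $0\le k\le\lceil\log_2(C_2mn)\rceil$, solve the Lasso with penalty $2^{-k}\rho$, and apply $H$ to get $w_k$.
4. Put $u_k=H(w_k+D(w_k))$.
5. Among $u_*$ and the $u_k$, return a vector $\tilde x$ minimizing $\|D(\cdot)\|_\infty$.

Theorem 1(b) and (22) give $\|u_*-\bar x\|_2\le C(1+\alpha)\sqrt n\,\tau$. So $\rho\le C_2mn\tau$, by (23).

If $\rho\le\tau$, then (23) gives $\|u_*-\bar x\|_\infty\le8\tau$.

If $\rho>\tau$, then some penalty $2^{-k}\rho$ lies in $[\tau,2\tau]$, and it is independent of batch 3. Theorem 1(a) or (c), with (22), gives $\|w_k-\bar x\|_2\le C\tau\sqrt s$. The first inequality in (23), with (22), then gives $\|u_k-\bar x\|_\infty\le C\tau$.

In both cases some candidate is within $C\tau$ of $\bar x$ in $\ell_\infty$. By (23) for batch 5, so is $\tilde x$. Since $\tilde x-\bar x$ is $4s$-sparse, both claimed bounds follow. The total failure probabilities are $O(\varepsilon)$ and $0.04+O(\varepsilon)$, respectively. ∎

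## 7. Proof of Proposition 3

Index the coordinates by the binary vector space $\mathbb Z_2^{4k}$, with Walsh characters $\chi_\omega$. Draw $\omega$ uniformly and toss an independent fair coin. On heads put $a=\sqrt{2/n}\,\chi_0$. On tails put $a=\sqrt2\,\chi_\omega\mathbf 1_{\omega\ne0}$. Then
$$\mathbb Ea^*a=\frac1n\sum_\omega\chi_\omega^*\chi_\omega=I,\qquad\mu=2.$$
Let every entry of $x$ equal $1/n$.

We first find a $k$-dimensional subspace $V$ whose annihilator $V^\perp$ contains none of $\omega_1,\dots,\omega_m$. This is a special case of the second-moment argument of [7].

Let $X$ count such subspaces, and put $q=2^{-k}$. Each $V$ qualifies with probability $(1-q)^m$. If $\dim(V\cap V')=j$, the probability that both qualify, divided by $(1-q)^{2m}$, equals
$$\Big(1+\frac{q^2(2^j-1)}{(1-q)^2}\Big)^m\le e^{4mqj/k}=e^{kj/2}\le2^{kj}.$$
Here we used $2^j-1\le j2^k/k$.

For independent uniform $V,V'$, a union bound over linearly independent $j$-tuples in $V$ gives
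$$\mathbb P(\dim(V\cap V')\ge j)\le2^{kj}2^{-3kj}.$$
Therefore
$$\mathbb P(X=0)\le\frac{\operatorname{Var}X}{(\mathbb EX)^2}\le\sum_{j\ge1}2^{-kj}\le2^{1-k}.$$

Suppose that such a $V$ exists and that at least one coin shows heads. This has probability at least $1-2^{2-k}$. Put $u=2^{-k}\mathbf 1_V$. Both $u$ and $x$ have coordinate sum $1$, and every tails row annihilates both. So $Au=Ax$.

A heads row forces every feasible vector to have coordinate sum $1$, and hence $\ell_1$ norm at least $1$. Thus $u$ is a basis pursuit minimizer. Finally,
$$\|u-x\|_2^2=2^{-k}-1/n\ge2^{-k-1},\qquad\frac{\alpha\|x-x_s\|_1}{\sqrt s}\le\sqrt{\frac{2\log(2n)\log(2m)}m}\le C2^{-k/2}.\qquad∎$$
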